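\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Assumption}{Assumption}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dir}{\mathbf e}

\begin{document}

\title[Random walks in reversible environments]{Random walks in reversible dynamic random environments without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
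We study random walks on $\bbZ^d$ whose jump rates are local functions of a finite--range particle system that is reversible for a product measure. Nothing is assumed about the relaxation of the particle system: it may be conservative, gapless, or not even ergodic. For every elliptic walk, in every dimension, we prove that $X_t/t$ converges almost surely. The limit has at most two non--zero values, and these point in opposite directions. If the local drift has a positive component in some fixed direction, however small, we prove a law of large numbers with deterministic velocity and an averaged invariance principle with non--degenerate covariance, and we construct the steady state seen by the walker. The proofs rest on a weighted entropy inequality, which shows that in all such particle systems information spreads at most diffusively.
\end{abstract}
\maketitle

\section{Introduction}

A random walk in a dynamic random environment reads its jump rates from an autonomous stochastic process on $\bbZ^d$. The history of the walk biases the law of the medium around it, and a limit theorem requires a reason for this bias to be forgotten.

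In most general results the reason is that the environment mixes in time. Mixing that is uniform in the initial configuration is used in \cite{AHR,DKL,RV}. Avena, Blondel and Faggionato \cite{ABF} replaced it by a Poincar\'e inequality, which covers many kinetically constrained models, for walks that differ from a reference walk by less than the spectral gap. In dimension one, polynomial decay of time correlations gives a law of large numbers \cite{BHT,Al}.

Conservative systems fall outside these theories, and the known results use special features of each model. For the symmetric exclusion process on $\bbZ$ see \cite{ASV,HuS,HKT,CKR}. For independent random walks see \cite{HHSST,BHSST} and \cite{BV}, where the absence of a general theory for slowly mixing environments is pointed out. The closest general statement is due to Arcanjo, Baldasso, Hil\'ario and dos Santos \cite{ABHS}. They prove a law of large numbers in dimension one, assuming a bound on the speed at which dependence propagates in the environment and a quantitative estimate showing that the walk is faster. In their applications the local drift has to be large.

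In this work we make no assumption on mixing in time. We ask only that the environment be a finite--range system, reversible for a product measure. We show that in every such system dependence propagates at speed zero, and in fact diffusively (Theorem \ref{th:light}). We draw two consequences, valid in all dimensions. Every elliptic walk has an asymptotic velocity (Theorem \ref{th:lln}); no smallness or ballisticity condition is needed. Every elliptic non--nestling walk satisfies a non--degenerate invariance principle (Theorem \ref{th:clt}). To our knowledge, Theorem \ref{th:lln} was not available in the literature for the symmetric exclusion process in $d\ge2$, and neither theorem was known for kinetically constrained lattice gases.

Our main tool is the entropy of the region ahead of the walker, conditionally on the region behind. We combine the free energy computation of Holley and Stroock \cite{HoS} (see also \cite{JK}) with exponential weights as in Davies' method \cite{Da}. A diffusive localization of the semigroup in $L^2$ is known as the cutoff estimate \cite{JLQY,GGM}. It concerns a function of the configuration at a single time. The entropy version has the advantage that it survives conditioning on many observations, chosen adaptively, which is what a walker makes. We also use the environment--independent steps of Comets and Zeitouni \cite{CZ}, and the idea of Rassoul-Agha \cite{RA} of comparing the law seen by the walker with the equilibrium law only on half--spaces.

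Let us say what we do not prove. Theorem \ref{th:lln} leaves up to three possible velocities, and we do not show that only one occurs. It is the dynamic counterpart of the conditional law of large numbers of Sznitman and Zerner \cite{SZ,Z}. Our class contains static i.i.d.\ environments, where for $d\ge2$ the remaining step is a directional zero--one law, proved in \cite{ZM} for $d=2$ and in \cite{O} for $d\geq3$. Those arguments use that two paths through the same site meet the same environment, which fails here. We also say nothing about fluctuations of nestling walks. Unlike \cite{ABF}, we treat only product measures and jumps of finite range.

\medskip
\noindent{\bf Outline of the paper.} Section \ref{s:rw} states the results on random walks and Section \ref{s:info} the result on particle systems. The latter is proved in Section \ref{s:light}. Section \ref{s:constr} gives a construction of the walk, and Section \ref{s:cone} shows that the environment in a forward cone forgets what lies behind it. Theorem \ref{th:lln} is proved in Section \ref{s:lln}, and Theorem \ref{th:clt} in Sections \ref{s:clt} and \ref{s:nondeg}.

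\section{Random walks in reversible environments}\label{s:rw}

\subsection{Processes and assumptions}
Let $E$ be a finite set with at least two elements, $\Omega=E^{\bbZ^d}$, and $\tau_x\eta(y)=\eta(x+y)$. Fix an integer $R\ge1$ and put
\[
B=[-R,R]^d\cap\bbZ^d,\qquad B_x=x+B,\qquad \varrho=R\sqrt d .
\]
The Euclidean norm is denoted by $|\cdot|$. For $\zeta\in E^B$, let $\sigma^{x,\zeta}$ be the configuration obtained from $\sigma$ by writing the pattern $\zeta$ in $B_x$.

\begin{Assumption}\label{as:env}
The measure $\mu$ on $\Omega$ is the product of copies of a fully supported law on $E$. The environment $(\sigma_t)_{t\ge0}$ has initial law $\mu$ and generator $L=\sum_xL_x$, where
\[
L_xf(\sigma)=\sum_{\zeta\in E^B}q\big((\tau_x\sigma)|_B,\zeta\big)\big[f(\sigma^{x,\zeta})-f(\sigma)\big].
\]
The rates $q\ge0$ satisfy $\mu_B(\zeta)q(\zeta,\zeta')=\mu_B(\zeta')q(\zeta',\zeta)$, where $\mu_B$ is the marginal of $\mu$ on $B$.
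\end{Assumption}

This defines a Feller process \cite{L}, whose semigroup $S(t)$ is self--adjoint in $L^2(\mu)$. Given the environment, the walk $(X_t)_{t\geq 0}$ starts at $0$ and jumps from $x$ to $x+y$ at rate $r(y,\tau_x\sigma_t)$.

\begin{Assumption}\label{as:rw}
The rate $r(y,\eta)\geq 0$ vanishes unless $y\in B\setminus\{0\}$, depends only on $\eta|_B$, and is positive when $|y|=1$.
\end{Assumption}

We write $\mathbf P$ for the joint law of the environment and the walk, and $j(\eta)=\sum_yy\,r(y,\eta)$ for the local drift.

\subsection{Some examples}
Assumption \ref{as:env} holds for all finite--range kinetically constrained spin models \cite{CMRT} at all densities in $(0,1)$, including critical densities and those at which infinite blocked clusters exist. It holds for the finite--range symmetric exclusion process, for exclusion with speed change reversible for a Bernoulli measure, for the Kob--Andersen and other constrained lattice gases, and for their versions with several species. The choice $q=0$ gives a static environment.

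Suppose that the rates of the walk are a perturbation of constant rates with non--zero drift. Then condition \eqref{nonnest} below holds as soon as the perturbation of the drift is smaller than the drift itself. The threshold does not involve the environment, whereas in \cite{ABF} it is the spectral gap.

\subsection{Main results}
Assumptions \ref{as:env} and \ref{as:rw} are in force from now on.

\begin{Theorem}[Asymptotic velocity]\label{th:lln}
The limit $V=\lim_{t\to\infty}X_t/t$ exists $\mathbf P$--a.s. For every unit vector $\dir$, it is a.s.\ constant on the event $\{V\cdot\dir>0\}$. In particular $V$ has at most two non--zero values, and if it has two then each is a negative multiple of the other.
\end{Theorem}

\begin{Corollary}
If $\limsup_t X_t\cdot\dir/t>0$ a.s.\ for some $\dir$, then $V$ is deterministic. If $d\ge2$ and the law of the walk is invariant under permutations and reflections of the coordinates, then $V=0$ a.s.
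\end{Corollary}

The second assertion holds because no line is invariant under all these symmetries.

\begin{Theorem}[Steady state and invariance principle]\label{th:clt}
Suppose that, for some unit vector $\dir$,
\begin{equation}\label{nonnest}
j(\eta)\cdot\dir>0\qquad\text{for all }\eta\in\Omega .
\end{equation}
\begin{itemize}
\item[(i)] The process $\tau_{X_t}\sigma_t$ has an invariant law $\mu_*$ such that $t^{-1}\int_0^tf(\tau_{X_s}\sigma_s)\,ds\to\mu_*(f)$ $\mathbf P$--a.s.\ for every local $f$. Moreover $V=\mu_*(j)$ a.s. There are $C,c>0$ such that $|\mu_*(f)-\mu(f)|\le Ce^{-ca}$ whenever $f:\Omega\to[0,1]$ is local and depends only on sites $x$ with $x\cdot\dir\ge a$.
\item[(ii)] Under $\mathbf P$, the process $n^{-1/2}(X_{nt}-ntV)_{t\geq 0}$ converges weakly to a Brownian motion with some covariance matrix $D$.
\item[(iii)] The matrix $D$ is positive definite.
\end{itemize}
\end{Theorem}

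\section{Spreading of information in reversible particle systems}\label{s:info}

This section concerns only the environment. A \emph{density} is a bounded probability density with respect to $\mu$. If $\sigma_0$ has density $h$, then $\sigma_t$ has density $S(t)h$. For $\Lambda\subset\bbZ^d$, let $f_\Lambda$ be the function obtained from $f$ by integrating the coordinates outside $\Lambda$ with respect to $\mu$. For a density $h$ set
\[
H(h\,|\,\Lambda)=\mu\big(h\log(h/h_\Lambda)\big).
\]
This is the relative entropy of $h\mu$ with respect to $h_\Lambda\mu$. It is convex in $h$ and non--increasing in $\Lambda$.

Let $\theta\in(0,1]$, and let $\phi:\bbZ^d\to\bbR$ satisfy $|\phi(x)-\phi(y)|\le2|x-y|$. Define the convex functional
\[
Z_\phi(h)=\int_\bbR e^{\theta a}H\big(h\,|\,\{\phi<a\}\big)\,da\in[0,\infty].
\]
By monotonicity in $\Lambda$,
\begin{equation}\label{HZ}
H\big(h\,|\,\{\phi<a\}\big)\le\theta e^{-\theta a}Z_\phi(h).
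\end{equation}

For a finite set $W\subset\bbZ^d\times[0,\infty)$, let $p_\sigma$ be the law of $(\sigma_t(x))_{(x,t)\in W}$ when $\sigma_0=\sigma$. Let $p^\Gamma_\sigma$ be the same law when the coordinates of $\sigma$ outside $\Gamma$ are first resampled from $\mu$. The conditional mutual information
\[
I(W,\Gamma)=\int\mu(d\sigma)\sum_{o\in E^W}p_\sigma(o)\log\frac{p_\sigma(o)}{p_\sigma^\Gamma(o)}
\]
measures how much the observations in $W$ depend on the initial configuration outside $\Gamma$.

\begin{Theorem}[Diffusive light cone]\label{th:light}
There are $A\ge1$ and $\theta_0\in(0,1]$, depending only on the environment, such that the following holds for all $\theta\le\theta_0$ and all $\phi$ as above.
\begin{itemize}
\item[(i)] For every density $h$ and $t\ge0$, $\;Z_\phi(S(t)h)\le e^{A\theta^2t}Z_\phi(h)$.
\item[(ii)] For every finite $W$ and $a\in\bbR$,
\[
I\big(W,\{\phi>a\}\big)\le\log|E|\sum_{(x,t)\in W}e^{-\theta(\phi(x)-a)+A\theta^2t}.
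\]
\end{itemize}
\end{Theorem}

\begin{Remark}
Let $W\subset\Delta\times[0,t]$ and $0<\ell\le t$. Taking $\phi=-\mathrm{dist}(\cdot,\Delta)$ and $\theta$ a small multiple of $\ell/t$ gives
\[
I\big(W,\{\mathrm{dist}(\cdot,\Delta)<\ell\}\big)\le|W|\log|E|\;e^{-c\ell^2/t}.
\]
The usual finite speed of propagation is informative only when $\ell$ exceeds a fixed multiple of $t$. The improvement comes from reversibility.
\end{Remark}

\section{Proof of Theorem \ref{th:light}}\label{s:light}

\subsection{Proof of Item (i)}
We first work in a finite box $K$, with generator $L_K=\sum_{x:B_x\subset K}L_x$ and a strictly positive density $h$ on $E^K$. Put
\[
\cE_x(f,g)=-\mu(fL_xg)=\sum_{\{\sigma,\sigma'\}}m_x(\sigma,\sigma')\big(f(\sigma)-f(\sigma')\big)\big(g(\sigma)-g(\sigma')\big).
\]
Here $m_x(\sigma,\sigma')$ is $\mu(\sigma)$ times the rate of $\sigma\to\sigma'$ under $L_x$, and is symmetric. Define
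\[
D_x=\cE_x(h,\log h),\quad T_x(\Lambda)=-D_x+\cE_x(h,\log h_\Lambda),\quad H_x(\Lambda)=\mu\Big(h\log\frac{h_{\Lambda\cup B_x}}{h_\Lambda}\Big).
\]
Along the flow $\partial_th=L_Kh$ we have $\frac d{dt}H(h\,|\,\Lambda)=\sum_xT_x(\Lambda)$.

\begin{Lemma}\label{l:block}
If $B_x\cap\Lambda=\emptyset$ then $T_x(\Lambda)=-D_x$. If $B_x\subset\Lambda$ then $T_x(\Lambda)\le0$. In all cases, for every $\alpha\ge1$,
\[
T_x(\Lambda)\le C_0\big(\alpha D_x+\alpha^{-1}H_x(\Lambda)\big),
\]
where $C_0\ge1$ depends only on $q$ and $\mu_B$.
\end{Lemma}

\begin{proof}
In the first case $L_x\log h_\Lambda=0$. In general, put $h'=h_{\Lambda\cup B_x}$ and $g=h'/h_\Lambda$. The operator $L_x$ commutes with integration over coordinates outside $B_x$, so
\[
\cE_x(h,\log h_\Lambda)=\cE_x(h',\log h')-\cE_x(h',\log g).
\]
The function $(u,w)\mapsto(u-w)\log(u/w)$ is jointly convex, so $\cE_x(h',\log h')\le D_x$. Hence
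\begin{equation}\label{Tg}
T_x(\Lambda)\le-\cE_x(h',\log g).
\end{equation}
If $B_x\subset\Lambda$ then $g=1$, which proves the second claim.

For the third, note that $g$ is a conditional density of at most $|B|$ coordinates. Thus $g\le G:=1/\min\mu_B$. Order each pair so that $u=h'(\sigma)\ge w=h'(\sigma')$. Its contribution to the right side of \eqref{Tg} is at most
\[
m_x(\sigma,\sigma')\,(u-w)\big(\log^-g(\sigma)+\log^+g(\sigma')\big).
\]
Since $(u-w)^2/u\le(u-w)\log(u/w)$, for every $z\ge0$ we have
\begin{equation}\label{young}
(u-w)z\le\alpha(u-w)\log(u/w)+uz^2/\alpha .
\end{equation}
We apply this with $z=\log^-g(\sigma)$, for which $uz^2\le(h'\log^2g)(\sigma)$. If $u\le2w$, we also apply it with $z=\log^+g(\sigma')$, for which $uz^2\le2(h'\log^2g)(\sigma')$. If $u>2w$, we use instead
\[
(u-w)\log^+g(\sigma')\le\frac{\log G}{\log2}(u-w)\log(u/w).
\]
Summing over pairs and using that the rates are bounded gives
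\[
T_x(\Lambda)\le C\alpha D_x+C\alpha^{-1}\mu(h_\Lambda\, g\log^2g).
\]
On $[0,G]$ we have $g\log^2g\le C(g\log g-g+1)$. Since $\mu\big(h_\Lambda(g\log g-g+1)\big)=H_x(\Lambda)$, the lemma follows.
\end{proof}

Write $\Lambda_a=\{\phi<a\}$, $\phi_x=\min_{B_x}\phi$ and $l=4\varrho$. The block $B_x$ is disjoint from $\Lambda_a$ if $a\le\phi_x$, and contained in $\Lambda_a$ if $a>\phi_x+l$. By Lemma \ref{l:block},
\[
\int e^{\theta a}T_x(\Lambda_a)\,da\le e^{\theta\phi_x}D_x\Big(-\frac1\theta+C_0\alpha l e^{\theta l}\Big)+\frac{C_0}\alpha\int_{\phi_x}^{\phi_x+l}e^{\theta a}H_x(\Lambda_a)\,da .
\]
Take $\theta_0=1/(3C_0l)$ and $\alpha=\theta_0/\theta$. Then the first term on the right is non--positive.

Fix $a$. The blocks with $\phi_x<a$ lie in $\Lambda_{a+l}$, and they can be split into $|B|$ families of pairwise disjoint blocks. Relative entropy with respect to a product measure is superadditive over disjoint sets of coordinates. Applying this conditionally on the configuration in $\Lambda_a$, we get
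\[
\sum_{x:\,\phi_x<a}H_x(\Lambda_a)\le|B|\big(H(h\,|\,\Lambda_a)-H(h\,|\,\Lambda_{a+l})\big).
\]
Therefore
\[
\frac d{dt}Z_\phi(h)\le\frac{C_0|B|}{\alpha}(1-e^{-\theta l})Z_\phi(h)\le A\theta^2Z_\phi(h),\qquad A:=3C_0^2l^2|B| .
\]
This proves (i) in finite volume.

Now let $h$ be any density and put $h^{K}=(1-|K|^{-1})h_K+|K|^{-1}$. Relative entropy decreases under taking marginals, and $(h_\Lambda)_K=(h_K)_\Lambda$. Together with convexity this gives $Z_\phi(h^K)\le Z_\phi(h)$. As $K\uparrow\bbZ^d$, the densities $e^{tL_K}h^K$ stay bounded and converge in $L^1(\mu)$ to $S(t)h$. So each $H(\cdot\,|\,\Lambda_a)$ converges, and Fatou's lemma concludes. \qed

\subsection{Proof of Item (ii)}
We need the effect of one observation.

\begin{Lemma}\label{l:obs}
Let $\sigma$ have density $h$, and let $\hat h$ be its conditional density given $\sigma(x)$. Then the expectation of $Z_\phi(\hat h)$ is at most $Z_\phi(h)+\theta^{-1}e^{\theta\phi(x)}\log|E|$.
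\end{Lemma}

\begin{proof}
On the event $\{\sigma(x)=i\}$, the ratio $\hat h/\hat h_\Lambda$ is $h/h_\Lambda$ divided by the conditional probability of that event given $\sigma|_\Lambda$. So the expectation of $H(\hat h\,|\,\Lambda)-H(h\,|\,\Lambda)$ is the Shannon entropy of $\sigma(x)$ given $\sigma|_\Lambda$. This is at most $\log|E|$, and it is zero if $x\in\Lambda$. Now take $\Lambda=\Lambda_a$ and integrate over $a\le\phi(x)$.
\end{proof}

Let $\pi$ be the conditional density of $\sigma_0$ given $(\sigma_t(x))_{(x,t)\in W}$ in the stationary process. By Bayes' formula, $I(W,\Gamma)$ is the expectation of $H(\pi\,|\,\Gamma)$. By reversibility we may instead condition on $(\sigma_{-t}(x))_{(x,t)\in W}$. Then $\pi$ is obtained from the constant density $1$ by alternately conditioning on one site and applying the semigroup. Item (i) and Lemma \ref{l:obs}, used with $-\phi$, bound the expectation of $Z_{-\phi}(\pi)$ by
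\[
\theta^{-1}\log|E|\sum_{(x,t)\in W}e^{-\theta\phi(x)+A\theta^2t}.
\]
Apply \eqref{HZ} to the set $\{-\phi<-a\}$. \qed

\section{A construction of the walk}\label{s:constr}

After a linear change of time we may assume $\sum_yr(y,\eta)\le1$. Let $\kappa=\min_{|y|=1,\eta}r(y,\eta)>0$. Choose $J:\Omega\times[0,1]\to B$, depending on $\eta$ only through $\eta|_B$, such that $\{u:J(\eta,u)=y\}$ has measure $r(y,\eta)$ for $y\ne0$. We arrange that, for $|y|=1$, this set contains an interval $I_y$ of length $\kappa$ that does not depend on $\eta$.

The \emph{marks} $U_n,s_n$, $n\geq0$, are independent of each other and of the environment. Each $U_n$ is uniform on $[0,1]$ and each $s_n$ is exponential with mean one. Put $t_n=s_0+\dots+s_{n-1}$, $Y_0=0$ and
\[
\xi_n=\sigma_{t_n},\qquad\eta_n=\tau_{Y_n}\xi_n,\qquad Y_{n+1}=Y_n+J(\eta_n,U_n).
\]
We write $\bbP_\sigma$, $\bbP_h$, $\bbP_\mu$ for the law of this system when $\xi_0=\sigma$, when $\xi_0$ has density $h$, and when $\xi_0$ has law $\mu$. Let $s_{-1}$ be one more exponential variable, and let $N(t)=\#\{n\geq0:s_{-1}+t_n\le t\}$. By stationarity of the environment, $(Y_{N(t)})_{t\geq0}$ under $\bbP_\mu$ has the law of $(X_t)_{t\geq0}$ under $\mathbf P$.

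The chain $(\xi_n)$ has kernel $P=\int_0^\infty e^{-t}S(t)\,dt$. The process $(\eta_n)$ is also a Markov chain, and we let $Q^nh$ be the density of $\eta_n$ under $\bbP_h$. If $\sigma$ has density $h$, we denote by $h^x$ the density of $\tau_x\sigma$. Dropping the indicator, we get for $g\ge0$
\begin{equation}\label{dom}
\bbE_h\big[\one_{\{Y_n=x\}}g(\eta_n)\big]\le\bbE_h\big[g(\tau_x\xi_n)\big]=\mu\big(g\,(P^nh)^x\big).
\end{equation}
Since $|Y_n|\le\varrho n$, this shows in particular that $Q^nh$ exists and is bounded.

From now on $\dir$ is a unit vector, and $v$ and $\theta$ satisfy
\begin{equation}\label{param}
0<v\le d^{-1/2},\qquad0<\theta\le\min\{\theta_0,\,v/(32A)\}.
\end{equation}
Constants $C,c>0$ may depend on the model and on $\dir,v,\theta$. We write $Z$ for $Z_\phi$ with $\phi(x)=x\cdot\dir$. A change of variable gives $Z(h^x)=e^{-\theta x\cdot\dir}Z(h)$. Also $\bbE e^{A\theta^2s_0}\le e^{2A\theta^2}\le e^{\theta v/16}$. By Theorem \ref{th:light} and convexity,
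\begin{equation}\label{move}
Z\big((P^nh)^x\big)\le e^{-\theta x\cdot\dir+\theta vn/16}Z(h).
\end{equation}
Pinsker's inequality and \eqref{HZ} give, for every $g:\Omega\to[0,1]$,
\begin{equation}\label{pinsker}
\big|\mu(hg)-\mu\big(h\,g_{\{x\cdot\dir<a\}}\big)\big|\le e^{-\theta a/2}\sqrt{Z(h)}.
\end{equation}
If $g$ depends only on $\{x\cdot\dir\ge a\}$, the second expectation equals $\mu(g)$.

Choose $y\in\bbZ^d$ with $|y|=1$ and $y\cdot\dir\ge d^{-1/2}$. If $U_0,\dots,U_{\ell-1}\in I_y$, the walk makes $\ell$ steps equal to $y$, whatever the environment is. Hence, with $h^{[\ell]}=(P^\ell h)^{\ell y}$,
\begin{equation}\label{forced}
Q^\ell h\ge\kappa^\ell h^{[\ell]},\qquad Z(h^{[\ell]})\le e^{-\theta v\ell/2}Z(h).
\end{equation}

Finally, let $\cG_n$ be generated by $(U_i,s_i,\eta_i|_B)_{i<n}$. Let $\pi_n$ be the conditional density of $\eta_n$ given $\cG_n$, and put $Z_n=Z(\pi_n)$. Given $\cG_n$, the system seen from $(Y_n,n)$ has law $\bbP_{\pi_n}$. To pass from $\pi_n$ to $\pi_{n+1}$ one conditions on $\eta_n|_B$, translates by $Y_{n+1}-Y_n$, and applies $S(s_n)$. Let $Z_n'$ be the value of $Z$ after the first of these operations. Lemma \ref{l:obs} and Theorem \ref{th:light} give
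\begin{equation}\label{filter}
\bbE[Z_n'\,|\,\cG_n]\le Z_n+b,\qquad Z_{n+1}\le e^{-\theta(Y_{n+1}-Y_n)\cdot\dir+A\theta^2s_n}Z_n',
\end{equation}
where $b=\theta^{-1}e^{\theta\varrho}|B|\log|E|$. The pair $(U_n,s_n)$ is independent of $\cG_n$ and $\eta_n$ taken together.

\section{Loss of memory in a forward cone}\label{s:cone}

A bound on $Z(h)$ says almost nothing about the region far behind the origin. We now show that this region has little influence on a cone that moves forward at speed $v$. Put $M=\varrho+1$, $\delta=v/(2M)$ and $\psi(x)=x\cdot\dir-\delta|x|$. For real $k\ge1$ and integers $n\ge0$ define
\[
W_k=\big\{(x,n):\ |x|\le M(n+k),\ x\cdot\dir\ge vn-k\big\},\qquad\Gamma_n=\{\psi>vn/4-2k\}.
\]
A \emph{$k$--functional} is a measurable function, with values in $[0,1]$, of the marks and of $(\xi_n(x))_{(x,n)\in W_k}$. As long as
\begin{equation}\label{incone}
Y_n\cdot\dir\ge vn-k+\varrho,
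\end{equation}
the walk reads the environment only in $W_k$. So an event of the walk defines a $k$--functional if it implies \eqref{incone} at all times up to its horizon.

\begin{Proposition}\label{p:cone}
Let $F$ be a $k$--functional and $f(\sigma)=\bbE_\sigma F$. For every density $h$,
\[
\mu\big(h\,|f-f_{\Gamma_0}|\big)+\big|\bbE_hF-\bbE_\mu F\big|\le C\Big(e^{-ck}+e^{2\theta k}\sqrt{Z(h)}\Big),
\]
where $C,c$ do not depend on $k$, $F$ or $h$.
\end{Proposition}

\begin{proof}
Let $\omega_n$ consist of the marks of index less than $n$ and the values $\xi_i(x)$ with $(x,i)\in W_k$, $i<n$. By approximation in $L^1(\bbP_\mu)$ we may assume that $F$ is a function of $\omega_{N+1}$ for some $N$. Using the Markov property, define for all $\omega$ and $\sigma$
\[
f_n(\omega,\sigma)=\bbE[F\,|\,\omega_n=\omega,\ \xi_n=\sigma],\qquad\tilde f_n(\omega,\cdot)=\big(f_n(\omega,\cdot)\big)_{\Gamma_n},
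\]
\[
d_n(\omega,\sigma)=\bbE\big[\tilde f_{n+1}(\omega_{n+1},\xi_{n+1})\,\big|\,\omega_n=\omega,\ \xi_n=\sigma\big]-\tilde f_n(\omega,\sigma).
\]
Since $\tilde f_{N+1}=F$ and $\tilde f_0=f_{\Gamma_0}$,
\begin{equation}\label{tele}
f(\sigma)-f_{\Gamma_0}(\sigma)=\sum_{n=0}^N\bbE_\sigma\big[d_n(\omega_n,\xi_n)\big].
\end{equation}

{\bf Step 1: $d_n$ is small in equilibrium.} Consider the random set
\[
W=\{(x,t_i):\ (x,n+i)\in W_k,\ 0\le i\le N-n\}.
\]
Let $\eps_n(\sigma)$ be the total variation distance between $p_\sigma$ and $p_\sigma^{\Gamma_n}$ for this set, averaged over the marks. Then $|f_n(\omega,\cdot)-\tilde f_n(\omega,\cdot)|\le\eps_n$ for every $\omega$. The expression defining $d_n$ vanishes if $\tilde f$ is replaced by $f$, so
\[
|d_n(\omega,\cdot)|\le\eps_n+P\eps_{n+1}\qquad\text{for every }\omega .
\]
If $(x,m)\in W_k$ then $\psi(x)\ge vm/2-3k/2$. Pinsker's inequality and Theorem \ref{th:light}(ii), with $\phi=\psi$, give
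\[
\mu(\eps_n)^2\le C\sum_{i\ge0}(n+i+k)^de^{-\theta(vn/4+vi/2+k/2)+\theta vi/16}\le Ce^{-c(n+k)}.
\]

{\bf Step 2: $d_n$ hardly depends on the region behind.} Let $\Pi_n=\{x\cdot\dir\ge vn/8-3k\}$. Every $x\in\Gamma_n$ is at distance at least $\delta|x|+vn/8+k$ from $\Pi_n^c$. Also $\Gamma_{n+1}\subset\Gamma_n$, and $x\in\Gamma_n$ whenever $(x,n)\in W_k$.

Take two configurations that agree on $\Pi_n$, and run them with the same graphical construction. By the usual finite speed of propagation, they differ at $x$ at time $t$ with probability at most $\min\{1,Ce^{Ct-c\,\mathrm{dist}(x,\Pi_n^c)}\}$. After an independent exponential time this gives $Ce^{-c\,\mathrm{dist}(x,\Pi_n^c)}$, with a smaller $c$. The sum over $x\in\Gamma_n$ is at most $Ce^{-c(n+k)}$. Hence $d_n(\omega,\sigma)$ changes by at most $Ce^{-c(n+k)}$ when $\sigma$ is modified outside $\Pi_n$. Averaging over such modifications and using Step 1,
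\[
|d_n(\omega,\sigma)|\le(\eps_n+P\eps_{n+1})_{\Pi_n}(\sigma)+Ce^{-c(n+k)}.
\]

{\bf Step 3: conclusion.} The first term on the right takes values in $[0,2]$, does not depend on $\omega$, and depends on $\sigma$ only in $\Pi_n$. Under $\bbP_h$ the configuration $\xi_n$ has density $P^nh$. By Step 1, \eqref{move} and \eqref{pinsker},
\[
\bbE_h|d_n(\omega_n,\xi_n)|\le Ce^{-c(n+k)}+2e^{3\theta k/2-\theta vn/32}\sqrt{Z(h)}.
\]
Summing over $n$ in \eqref{tele} bounds $\mu(h|f-f_{\Gamma_0}|)$. Since $\Gamma_0\subset\Pi_0$, \eqref{pinsker} also gives $|\mu(hf_{\Gamma_0})-\mu(f)|\le e^{3\theta k/2}\sqrt{Z(h)}$, and the bound on $|\bbE_hF-\bbE_\mu F|$ follows.
\end{proof}

\section{Proof of Theorem \ref{th:lln} (asymptotic velocity)}\label{s:lln}

Since $N(t)/t\to1$, it is enough to study $Y_n/n$ under $\bbP_\mu$. Fix $\dir,v,\theta$ as in \eqref{param}, and let
\[
\mathcal B_v=\big\{\limsup\nolimits_nY_n\cdot\dir/n>3v\big\}.
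\]

\subsection{Times of bounded entropy}
Call $n$ a \emph{record} if $(Y_n-Y_i)\cdot\dir\ge2v(n-i)$ for all $i<n$.

\begin{Lemma}\label{l:fresh}
There is a constant $K$ such that, a.s.\ on $\mathcal B_v$, the set of records $n$ with $Z_n\le K$ has positive upper density.
\end{Lemma}

\begin{proof}
Put $\rho_n=e^{A\theta^2s_n-\theta v/16}Z_n'/(Z_n+b)$. By \eqref{filter}, $\bbE[\rho_n\,|\,\cG_n]\le1$ and
\[
Z_{n+1}\le e^{-\theta(Y_{n+1}-Y_n)\cdot\dir+\theta v/16}\rho_n(Z_n+b).
\]
Since $Z_0=0$, iteration shows that at every record $n$
\[
Z_n\le\hat Z_n:=b\sum_{i<n}e^{-\theta v(n-i)}\rho_i\cdots\rho_{n-1}.
\]
We have $\sup_n\bbE\hat Z_n<\infty$ and $\hat Z_{n+1}=e^{-\theta v}\rho_n(\hat Z_n+b)$. So $\zeta_n=\hat Z_n^{1/2}$ is bounded in $L^2$, and
\[
\bbE[\zeta_{n+1}\,|\,\cG_n]\le e^{-\theta v/2}(\zeta_n+\sqrt b).
\]
Sum this over $n$ and use the strong law for martingale differences bounded in $L^2$. This gives $\limsup_NN^{-1}\sum_{n\le N}\zeta_n\le C$ a.s. Hence $\{n:\hat Z_n>K\}$ has upper density at most $C/\sqrt K$.

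The running maximum of $Y_n\cdot\dir-2vn$ increases only at records, each time by at most $\varrho$. On $\mathcal B_v$ it exceeds $vN$ at infinitely many times $N$. So the records have upper density at least $v/\varrho$, and it suffices to take $C/\sqrt K<v/\varrho$.
\end{proof}

\subsection{Tubes}
Call $(w,\eps)\in\mathbb Q^d\times\mathbb Q$ \emph{admissible} if $0<\eps\le v/16$ and $w\cdot\dir\ge2v-\eps$. For an integer $a\ge1$ and $m\le\infty$ define
\[
\cT_m(w,\eps,a)=\big\{|Y_i-iw|\le\eps i+a\ \text{ for all }i\le m\big\},
\]
\[
\cA(w,\eps)=\big\{\limsup\nolimits_n|Y_n/n-w|\le\eps\big\}.
\]
For admissible $(w,\eps)$, the indicators of $\cT_m(w,\eps,a)$ and $\cT_m(w,2\eps,a)$ are $k$--functionals for every $k\ge a+\varrho$, by \eqref{incone}.

\begin{Lemma}\label{l:tube}
Let $(w,\eps)$ be admissible.
\begin{itemize}
\item[(i)] If $\bbP_\mu(\cA(w,\eps))=0$, then $\sup_{Z(h)\le K}\bbP_h(\cT_m(w,\eps,a))\to0$ as $m\to\infty$, for every $a$.
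\item[(ii)] If $\bbP_\mu(\cA(w,\eps))>0$, then $\inf_{Z(h)\le K}\bbP_h(\cA(w,2\eps))>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Here constants may also depend on $w,\eps,a,K$. Fix $\ell<m$ and put $a'=\lceil2(\eps\ell+a)\rceil$. On $\cT_m(w,\eps,a)$, the position $x=Y_\ell$ satisfies $|x-\ell w|\le\eps\ell+a$, and the walk seen from time $\ell$ realizes $\cT':=\cT_{m-\ell}(w,\eps,a')$. By \eqref{dom},
\[
\bbP_h(\cT_m(w,\eps,a))\le\sum_{|x-\ell w|\le\eps\ell+a}\bbP_{(P^\ell h)^x}(\cT').
\]
For these $x$ we have $x\cdot\dir\ge(2v-2\eps)\ell-a$, so $Z((P^\ell h)^x)\le Ce^{-\theta v\ell}$ by \eqref{move}. Apply Proposition \ref{p:cone} with $k=a'+\varrho$. Since $e^{2\theta k}\le Ce^{\theta v\ell/4}$, we obtain
\[
\bbP_h(\cT_m(w,\eps,a))\le C\ell^d\big(\bbP_\mu(\cT')+e^{-c\ell}\big).
\]
As $m\to\infty$, $\bbP_\mu(\cT')$ tends to $\bbP_\mu(\cT_\infty(w,\eps,a'))\le\bbP_\mu(\cA(w,\eps))=0$. Now let $\ell\to\infty$.

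(ii) For some $a$, the event $\cT=\cT_\infty(w,2\eps,a)$ has probability $p>0$ under $\bbP_\mu$. In Proposition \ref{p:cone} choose first $k$ large and then $z$ small, so that $\bbP_{h'}(\cT)\ge p/2$ whenever $Z(h')\le z$. Take $\ell$ with $e^{-\theta v\ell/2}K\le z$. The event $\cA(w,2\eps)$ contains $\cT$ and is invariant under time shifts. By \eqref{forced}, its $\bbP_h$--probability is at least $\kappa^\ell p/2$.
\end{proof}

\subsection{Conclusion}
Suppose that $\bbP_\mu(\mathcal B_v)>0$, and fix a rational $\eps\in(0,v/16]$. We claim that
\begin{equation}\label{claim}
\bbP_\mu(\cA(w,\eps))>0\quad\text{for some $w$ such that $(w,\eps)$ is admissible.}
\end{equation}
Let $\mathcal N_m(w,a)$ be the set of times $n$ such that $Z_n\le K$ and the walk $(Y_{n+i}-Y_n)_{i\geq0}$ realizes $\cT_m(w,\eps,a)$. The event $\{n\in\mathcal N_m(w,a)\}$ belongs to $\cG_{n+m}$, and its probability given $\cG_n$ is at most the supremum in Lemma \ref{l:tube}(i). Apply the strong law for martingale differences along each residue class modulo $m$. If \eqref{claim} fails, we conclude that a.s., for all admissible $w$ and all $a$,
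\begin{equation}\label{nodensity}
\text{the upper density of $\mathcal N_m(w,a)$ tends to $0$ as $m\to\infty$.}
\end{equation}

Fix a realization in $\mathcal B_v$ for which \eqref{nodensity} and Lemma \ref{l:fresh} hold. Label a time $n$ by $1$ if it is a record with $Z_n\le K$, and by $0$ otherwise. Consider the sequence of increments and labels, extended by zeros to negative times. Take the empirical measures of its shifts, along a subsequence on which the label $1$ has a positive limiting frequency. Any limit point $\mathbb M$ is a shift--invariant law on $(B\times\{0,1\})^{\bbZ}$.

With positive $\mathbb M$--probability the label at time $0$ is $1$. On that event, for every $i$, the sum of the $i$ preceding increments has $\dir$--component at least $2vi$. By the ergodic theorem, forward and backward averages of the increments have $\mathbb M$--a.s.\ the same limit. So on that event the forward averages converge to a vector with $\dir$--component at least $2v$. Hence there are an admissible $w$ and an integer $a$ such that, with $\mathbb M$--probability $\beta>0$, the label at $0$ is $1$ and $\cT_\infty(w,\eps,a)$ occurs. Each $\cT_m$ is a cylinder event, so every $\mathcal N_m(w,a)$ has upper density at least $\beta$. This contradicts \eqref{nodensity} and proves \eqref{claim}.

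Take $w$ as in \eqref{claim}. We have $\bbP_\mu(\cA(w,2\eps)\,|\,\cG_n)=\bbP_{\pi_n}(\cA(w,2\eps))$. By Lemmas \ref{l:fresh} and \ref{l:tube}(ii), a.s.\ on $\mathcal B_v$ this does not tend to $0$. By L\'evy's zero--one law, $\cA(w,2\eps)$ holds a.s.\ on $\mathcal B_v$. The vector $w=w(\eps)$ is deterministic. Letting $\eps\to0$, we see that $Y_n/n$ converges to a deterministic vector a.s.\ on $\mathcal B_v$.

The events $\mathcal B_v$ increase as $v\downarrow0$. So for each $\dir$ there is a deterministic $w_{\dir}$ such that
\[
Y_n/n\to w_{\dir}\qquad\text{a.s.\ on }\big\{\limsup\nolimits_nY_n\cdot\dir/n>0\big\}.
\]
Use this for a countable dense set of directions. Outside the union of the corresponding events, $Y_n/n\to0$. Thus $V$ exists, has countably many values, and is constant on each event $\{V\cdot\dir>0\}$. Two non--zero vectors lie in a common open half--space unless they point in opposite directions, which gives the last assertion. \qed

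\section{Proof of Theorem \ref{th:clt}--(i) and (ii)}\label{s:clt}

\subsection{A Lyapunov bound}
The drift $j$ takes finitely many values, so we can choose $v\le d^{-1/2}$ with $j\cdot\dir\ge4v$. Choose $\theta$ as in \eqref{param}, so small that $\int_0^1e^{-\theta J(\eta,u)\cdot\dir}du\le e^{-3\theta v}$ for all $\eta$. Then $e^{-\theta(Y_n\cdot\dir-3vn)}$ is a supermartingale, and for all $\sigma$
\begin{equation}\label{ballistic}
\bbP_\sigma(Y_n\cdot\dir<2vn)\le e^{-\theta vn},\qquad\bbP_\sigma(\exists n:\ Y_n\cdot\dir<2vn-a)\le e^{-\theta a}.
\end{equation}
By \eqref{filter}, $\bbE[Z_{n+1}\,|\,\cG_n]\le e^{-2\theta v}(Z_n+b)$. Put $K_1=b/(e^{2\theta v}-1)$. By convexity,
\begin{equation}\label{lyap}
Z(Q^nh)\le\bbE_hZ_n\le K_1+e^{-2\theta vn}\big(Z(h)-K_1\big).
\end{equation}
So the set of densities $\cC=\{h:Z(h)\le K_1+1\}$ contains $1$ and is preserved by $Q$.

\subsection{A contraction estimate}
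Let $\chi_n=(Y_{n+1}-Y_n,\,s_n,\,\eta_n|_B)$ and $\chi^{(n)}=(\chi_{n+i})_{i\ge0}$. Define the non--increasing sequence
\[
\Delta_n=\sup_{h,h'\in\cC}\big\|\bbP_h(\chi^{(n)}\in\cdot)-\bbP_{h'}(\chi^{(n)}\in\cdot)\big\|_{TV}\in[0,1].
\]

\begin{Proposition}\label{p:mix}
$\Delta_n\le Ce^{-c\sqrt n}$.
\end{Proposition}

\begin{proof}
We follow the scheme of Harris' theorem (see \cite{HM}), with a minorization that holds only in a finite window. Let $k\ge1$ be an integer and $\ell=C_1k$, where $C_1$ is a large integer independent of $k$. The window is
\[
\Lambda=\Gamma_0\cap\{x\cdot\dir<k\},\qquad\Gamma_0=\{\psi>-2k\}.
\]
It is contained in $\{|x|<3k/\delta\}$. Let $G$ be a measurable function with values in $[0,1]$, and put $u(\sigma)=\bbE_\sigma G(\chi^{(n+\ell)})$. Then $\bbE_hG(\chi^{(n+2\ell)})=\mu(u\,Q^\ell h)$.

{\bf Step 1: $\max u_\Lambda-\min u_\Lambda\le\Delta_n$.} For $\zeta\in E^\Lambda$, let $h_\zeta$ be the density of $\mu$ conditioned on $\sigma|_\Lambda=\zeta$. The entropy $H(h_\zeta\,|\,\{x\cdot\dir<a\})$ is at most $C|\Lambda|$, and it vanishes for $a\ge k$. So $Z(h_\zeta)\le Ck^de^{\theta k}$, and by \eqref{lyap} we have $Q^\ell h_\zeta\in\cC$ if $C_1$ is large. The claim follows from $u_\Lambda(\zeta)=\bbE_{Q^\ell h_\zeta}G(\chi^{(n)})$.

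{\bf Step 2: $|\mu((u-u_\Lambda)Q^\ell h)|\le Ce^{-ck}$ for $h\in\cC$.} Let $F$ be $G(\chi^{(n+\ell)})$ times the indicator that \eqref{incone} holds at all times. This is a $k$--functional. By \eqref{ballistic}, $f(\sigma)=\bbE_\sigma F$ satisfies $\|u-f\|_\infty\le Ce^{-\theta k}$. By \eqref{ballistic} and \eqref{dom},
\[
\mu\big(|f-f_{\Gamma_0}|\,Q^\ell h\big)\le e^{-\theta v\ell}+\sum_{|x|\le\varrho\ell,\ x\cdot\dir\ge2v\ell}\mu\big(|f-f_{\Gamma_0}|\,(P^\ell h)^x\big).
\]
By \eqref{move} and Proposition \ref{p:cone}, the sum is at most $C\ell^d(e^{-ck}+e^{2\theta k-\theta v\ell/2})$. For $C_1$ large we get $\mu(|u-u_{\Gamma_0}|\,Q^\ell h)\le Ce^{-ck}$. Finally $u_\Lambda=(u_{\Gamma_0})_{\{x\cdot\dir<k\}}$ and $Q^\ell h\in\cC$. So \eqref{pinsker} gives $|\mu((u_{\Gamma_0}-u_\Lambda)Q^\ell h)|\le Ce^{-\theta k/2}$.

{\bf Step 3: overlap on $\Lambda$.} We show that there is $p>0$, independent of $k$, such that for $h,h'\in\cC$ the marginals on $\Lambda$ of $Q^\ell h$ and $Q^\ell h'$ are at total variation distance at most $1-p$.

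Let $\mathcal D$ be the event that $Y_i\cdot\dir\ge2vi-k_0+\varrho$ for all $i$. By \eqref{ballistic} and Proposition \ref{p:cone}, we can choose $k_0$ and then $z>0$ with two properties. First, $\bbP_\sigma(\mathcal D)\ge7/8$ for all $\sigma$. Second, $|\bbE_gF-\bbE_\mu F|\le1/8$ for all $k_0$--functionals $F$ and all densities $g$ with $Z(g)\le z$. By \eqref{forced}, there is $\ell_0$ such that $Z(h^{[\ell_0]})\le z$ for all $h\in\cC$.

Put $m=\ell-\ell_0$, and take $C_1$ so large that $vm\ge3k/\delta$. On $\mathcal D$ we then have $(Y_m+\Lambda)\times\{m\}\subset W_{k_0}$. So for any set $\mathcal Y$ of patterns, the indicator of $\mathcal D\cap\{\eta_m|_\Lambda\in\mathcal Y\}$ is a $k_0$--functional. It follows that the marginal on $\Lambda$ of $Q^mh^{[\ell_0]}$ is within $1/4$ of that of $Q^m1$, and the same holds for $h'$. Since $Q^\ell h\ge\kappa^{\ell_0}Q^mh^{[\ell_0]}$, we can take $p=\kappa^{\ell_0}/2$.

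\smallskip
The three steps give $\Delta_{n+2C_1k}\le(1-p)\Delta_n+Ce^{-ck}$ for all $n$ and $k$. After $k$ iterations, $\Delta_{2C_1k^2}\le(1-p)^k+Ce^{-ck}/p$.
\end{proof}

\subsection{Conclusion}
Since $Q^m1\in\cC$ for all $m$, the laws $\bbP_\mu(\chi^{(n)}\in\cdot)$ form a Cauchy sequence in total variation. Their limit $\bbP^*$ is stationary. By \eqref{lyap} and Proposition \ref{p:mix},
\begin{equation}\label{conv}
\big\|\bbP_h(\chi^{(n)}\in\cdot)-\bbP^*\big\|_{TV}\le Ce^{-c\sqrt n}\qquad\text{whenever }n\ge C\log(2+Z(h)).
\end{equation}
Apply this to $h=\pi_m$, and use $\bbE_\mu Z_m\le K_1$ and Markov's inequality. Uniformly in $m$,
\[
\bbE_\mu\big\|\bbP_\mu(\chi^{(m+n)}\in\cdot\,|\,\cG_m)-\bbP^*\big\|_{TV}\le Ce^{-c\sqrt n}.
\]
Letting $m\to\infty$, we see that under $\bbP^*$ the sequence $(\chi_n)$ is strongly mixing, with coefficients $\alpha(n)\le Ce^{-c\sqrt n}$. In particular it is ergodic. By \eqref{conv}, shift--invariant events have the same probability under $\bbP_\mu$ and $\bbP^*$.

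\emph{Item (i).} Let $f$ be local. Enlarging $R$ does not change the process, so we may assume that $f$ depends only on $B$. Then $\bbE_\mu f(\eta_n)$ converges to a limit $\mu_*(f)$, and $n^{-1}\sum_{i<n}f(\eta_i)\to\mu_*(f)$ a.s. These limits define a probability measure $\mu_*$ on $\Omega$. The $\eta_i$ are the states of $\tau_{X_t}\sigma_t$ just before the rings of a Poisson clock of rate one. So
\[
\sum_{i<N(t)}f(\eta_i)-\int_0^tf(\tau_{X_s}\sigma_s)\,ds
\]
is a martingale with bounded jumps at bounded rate, and it is $o(t)$ a.s. This gives the convergence of time averages. The law $\mu_*$ is invariant, being a Ces\`aro limit of the laws of a Feller process. The martingale $X_t-\int_0^tj(\tau_{X_s}\sigma_s)ds$ gives $V=\mu_*(j)$ in the same way. The last assertion follows from \eqref{pinsker} and $Z(Q^n1)\le K_1$, used with the original value of $R$.

\emph{Item (ii).} Put $\Sigma_n=Y_n-t_nV$. Under $\bbP^*$ its increments are stationary and centered, and have all moments. We use the following consequence of \cite[Theorem 4]{KP}. For such an $\bbR^d$--valued sequence with $\alpha(n)\le Ce^{-c\sqrt n}$, the limit $D=\lim n^{-1}\mathrm{Cov}(\Sigma_n)$ exists, and $n^{-1/2}\Sigma_{\lfloor nt\rfloor}$ converges weakly to a Brownian motion with covariance $D$.

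The first $n^{1/4}$ increments are negligible. The law of the remaining ones under $\bbP_\mu$ is within $Ce^{-cn^{1/8}}$ of $\bbP^*$. So the invariance principle holds under $\bbP_\mu$, and since the increments have uniformly bounded fourth moments,
\begin{equation}\label{var}
\lim_nn^{-1}\bbE_\mu(u\cdot\Sigma_n)^2=u\cdot Du,\qquad u\in\bbR^d .
\end{equation}
Finally $X_t-tV=\Sigma_{N(t)}+(t_{N(t)}-t)V$. Almost surely $N(t)/t\to1$ and $t_{N(t)}-t=O(\log t)$, so the usual random time change gives (ii). \qed

\section{Proof of Theorem \ref{th:clt}--(iii)}\label{s:nondeg}

Fix $u\ne0$. For a density $h$ with $Z(h)<\infty$ put
\[
\gamma(h)=\sum_{n\ge0}\bbE_h\big[u\cdot(\Sigma_{n+1}-\Sigma_n)\big].
\]
The $n$th term equals $u\cdot(\bbE_h[Y_{n+1}-Y_n]-V)$. By \eqref{conv}, the series converges absolutely and $|\gamma(h)|\le C\log(2+Z(h))$. Under $\bbP_\mu$, the process $M_n=u\cdot\Sigma_n+\gamma(\pi_n)$ is a $\cG_n$--martingale, and $\gamma(\pi_n)$ is bounded in $L^2$. By \eqref{var}, $u\cdot Du=\lim n^{-1}\bbE_\mu M_n^2$.

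Choose $y\in\bbZ^d$ with $|y|=1$, $u\cdot y\ne0$ and $y\cdot\dir\ge0$. For an integer $\ell$, let $\mathcal F_n$ be the event
\[
U_n,\dots,U_{n+\ell-1}\in I_y,\qquad s_n+\dots+s_{n+\ell-1}\le1 .
\]
It is independent of $\cG_n$ and has a probability $p_\ell>0$ that does not depend on $n$. Given $\cG_n$ and $\mathcal F_n$, the density $h'$ of $\eta_{n+\ell}$ is a mixture of the densities $(S(t)\pi_n)^{\ell y}$ with $t\le1$. So $Z(h')\le e^{A\theta^2}Z_n$, whatever $\ell$ is. By the tower property, $\bbE_\mu[\gamma(\pi_{n+\ell})\,|\,\cG_n,\mathcal F_n]=\gamma(h')$.

The event $\{Z_n\le2K_1\}$ has probability at least $1/2$, and on it
\[
\big|\bbE_\mu[M_{n+\ell}-M_n\,|\,\cG_n,\mathcal F_n]\big|\ge\ell\,|u\cdot y|-|u\cdot V|-C,
\]
with $C$ independent of $\ell$ and $n$. Fix $\ell$ so that the right side is at least one. Then $\bbE_\mu(M_{n+\ell}-M_n)^2\ge p_\ell/2$ for all $n$. By orthogonality of martingale increments, $u\cdot Du\ge p_\ell/(2\ell)>0$. \qed

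\end{document}
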